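\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Cg}{\mathcal{C}_g}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\st}{{*}}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}

\begin{document}
\title{Whitham Deformations and the Conformal Types of\\ Minimal Surfaces in $\Sp^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study which compact Riemann surfaces can be conformally and minimally immersed in $\Sp^3$, a question raised by Bryant in 1982. Using deformations of the associated flat connections, we show that in every positive genus these surfaces lie in a countable union of real-analytic hypersurfaces of Teichm\"uller space. Thus almost no Riemann surface admits such an immersion. The same holds for all constant mean curvatures at once, in each three-dimensional space form, and with branch points allowed away from the totally umbilic case. In $\R^3$ the codimension is at least two.
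\end{abstract}

\section{Introduction}
This paper concerns the conformal structures carried by closed minimal surfaces in $\Sp^3$. Lawson~\cite{Law70} showed that every genus occurs. Bryant~\cite{Bry82} proved that every compact Riemann surface has a conformal minimal immersion into $\Sp^4$, and recorded that the same statement for $\Sp^3$ was unknown. For tori, Carberry~\cite{Car07} realised a dense set of rectangular conformal types and suggested that not every torus occurs. In genus two and above there is no comparable spectral curve theory, and we know of no earlier obstruction. We answer the question negatively in every genus $g\geq1$. The conformal types of closed surfaces of constant mean curvature $H$ in $\Sp^3$, $\R^3$ or $\mathbb{H}^3$, with $H$ ranging over all of $\R$, lie in countably many real-analytic hypersurfaces of Teichm\"uller space (Theorem~\ref{thm:main}). Branch points are permitted, provided the surface does not lie in a round sphere. For all but countably many values of $H$, and for every $H$ in $\R^3$, the codimension is at least two (Theorem~\ref{thm:fixed H}). Consequently, for almost every Riemann surface the dimension four in Bryant's theorem is the least possible (Corollary~\ref{cor:bryant}).

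The method resembles the treatment of harmonic tori by Carberry and Ogilvie~\cite{CO18}. They consider Whitham deformations, which preserve the periods of two differentials on a spectral curve, and form the Wronskian of the differentials and their variations. This Wronskian is governed by a polynomial of small degree. The closing conditions give it zeroes at $\zeta=\pm1$, and its constant term measures the change of conformal type. In higher genus we lose the spectral curve but keep the family of flat connections~\cite{Hit90,Bob91}. We replace the Wronskian by the symplectic pairing of Atiyah, Bott and Goldman~\cite{Gol84} between the derivatives of this family in the deformation parameter and in the spectral parameter. This is again a Laurent polynomial of small degree. Its zeroes force its leading coefficient onto a real line, so the conformal type cannot move in every direction. Whitham flows for symmetric surfaces of higher genus were introduced in~\cite{HHS18}, and gauge-theoretic formulae for the enclosed volume appear in~\cite{Hit02,HHT26}.

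For immersions, the resulting constraint is a known fact in another form. Surfaces of constant mean curvature are isothermic, and isothermic immersions are the critical points of the map sending an immersion to its conformal type~\cite{BPP08,KS13}. This alone does not bound the set of conformal types, because Sard's theorem fails for maps from infinite-dimensional spaces. We therefore establish the constraint for all deformations, including those in which branch points move or split, and combine it with an analytic finite-dimensional reduction of the kind used by Simon~\cite{Sim83}. No nondegeneracy assumption or area bound is needed.

Section~\ref{sec:prelim} lists the conditions on our surfaces and constructs the flat connections. Section~\ref{sec:deform} evaluates the Wronskian in two ways, which gives the central identity, Lemma~\ref{lem:identity}. Section~\ref{sec:analytic} can be read independently, and shows that the space of surfaces is a countable union of finite-dimensional manifolds. The two theorems are proved in Sections~\ref{sec:tangent} and~\ref{sec:fixed}. Section~\ref{sec:consequences} contains corollaries, including the non-orientable case, and says what remains open.

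\section{Preliminaries}\label{sec:prelim}
Let $Y$ be the oriented simply connected three-dimensional space form of curvature $\kappa\in\{1,0,-1\}$. In terms of the cross product on $TY$, its curvature tensor is
\begin{equation}\label{eqn:curvature}
R(U,V)Z=-\kappa\,(U\times V)\times Z .
\end{equation}
Let $M$ be a closed connected oriented surface of genus $g\geq 1$. Its Teichm\"uller space $\T$ has real dimension $d=2$ if $g=1$, and $d=6g-6$ otherwise. We describe a complex structure on $M$ by its Hodge star, so that $\st dx=dy$ and $\st dy=-dx$ in a holomorphic coordinate $z=x+iy$.

For a smooth map $f:M\to Y$, let $D$ be the pulled back connection on $E=f^*TY$, and also its exterior derivative. Put $\theta=df$, so that $D\theta=0$. For $E$-valued one-forms $\alpha,\beta$ we write
\begin{align*}
(\alpha\times\beta)(U,V)&=\alpha(U)\times\beta(V)-\alpha(V)\times\beta(U),\\
\ip{\alpha\wedge\beta}(U,V)&=\ip{\alpha(U),\beta(V)}-\ip{\alpha(V),\beta(U)} .
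\end{align*}
Both products are extended complex bilinearly. We consider triples $(\st,H,f)$, with $H\in\R$, that have the following properties.
\begin{enumerate}[label=(P.\arabic*)]
\item\label{P:conf} Conformality: $\ip{f_z,f_z}=0$.
\item\label{P:H} Constant mean curvature: $D\st\theta=H\,\theta\times\theta$. That is, $D_xf_x+D_yf_y=2Hf_x\times f_y$.
\item\label{P:full} Not spherical: $f(M)$ is not contained in a round two-sphere.
\end{enumerate}
Every conformal immersion of $M$ with constant mean curvature satisfies~\ref{P:full}, since otherwise $M$ would be an unbranched cover of a sphere. Without~\ref{P:full}, meromorphic functions would give examples of every conformal type.

\begin{defn}
Let $\Cg(\kappa,H)\subset\T$ be the set of conformal types that admit a map $f$ satisfying~\ref{P:conf}--\ref{P:full}, and let $\Cg(\kappa)=\bigcup_{H\in\R}\Cg(\kappa,H)$. A subset of $\T$ has \emph{codimension at least $k$} if it is contained in a countable union of real-analytic submanifolds of dimension at most $d-k$.
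\end{defn}

Write $\lambda=|f_x|=|f_y|$, so that $\lambda^2=2\ip{f_z,f_{\bar z}}$ and the area form is $d\sigma=\lambda^2dx\wedge dy$. Where $\lambda\neq0$, put $N=\lambda^{-2}f_x\times f_y$ and $q=\ip{D_zf_z,N}$. The Hopf differential is $q\,dz^2$. The following facts are standard.

\begin{lem}\label{lem:basic}
Suppose that~\ref{P:conf}--\ref{P:full} hold. Then $\theta$ has finitely many zeroes, $N$ extends smoothly across them, and $\kappa+H^2>0$. The Hopf differential is holomorphic and not identically zero.
\begin{proof}
Equation~\ref{P:H} can be written $D_{\bar z}f_z-iHf_{\bar z}\times f_z=0$. Thus $f_z$ is a holomorphic section for a smooth $\bar\partial$-operator on $E\otimes\C$, and such an operator has local holomorphic frames~\cite{KM58}. Since $f$ is not constant, near any point we have $f_z=z^me$ with $e$ smooth and nowhere zero. Hence the zeroes are isolated and $N=-i\,e\times\bar e/|e|^2$ is smooth. The Codazzi equation makes $q$ holomorphic away from the zeroes, and therefore everywhere.

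If $\kappa=H=0$ then $f$ is harmonic and so constant. If $\kappa=-1$ and $|H|\leq1$, let $u$ be the hyperbolic cosine of the distance from a point. Then
\[
(\partial_x^2+\partial_y^2)(u\circ f)=2\lambda^2\left(u+H\ip{\operatorname{grad}u,N}\right),
\]
which is positive wherever $\lambda\neq0$. This is impossible on a closed surface, so $\kappa+H^2>0$. Finally, if $q\equiv0$ then $f$ is totally umbilic on the connected set $\{\lambda\ne0\}$. As $\kappa+H^2>0$, its image then lies in a round sphere, contrary to~\ref{P:full}.
\end{proof}
\end{lem}

Directly from the definitions we have
\begin{equation}\label{eqn:algebra}
\begin{gathered}
\theta\times N=\st\theta,\qquad (\st\theta)\times N=-\theta,\qquad \ip{\theta\wedge\st\theta}=2\,d\sigma,\\
\theta\times\theta=\st\theta\times\st\theta=2N\,d\sigma,\qquad \theta\times\st\theta=0 .
\end{gathered}
\end{equation}
Define the smooth one-form $B=DN+H\theta$. Where $\lambda\neq0$, the Weingarten equations give
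\begin{equation}\label{eqn:B}
B=-2\lambda^{-2}\left(q\,f_{\bar z}\,dz+\bar q\,f_z\,d\bar z\right).
\end{equation}
Together with~\ref{P:conf}, this implies
\begin{equation}\label{eqn:B zero}
\ip{\theta\wedge B}=\ip{\st\theta\wedge B}=0,\qquad \theta\times B=0 .
\end{equation}

We now introduce the flat connections. For real numbers $s,r$ put
\[
A=s\,\theta+r\,\st\theta,\qquad \nabla Z=DZ+A\times Z .
\]
This connection preserves the metric and the cross product on $E$. By~\eqref{eqn:curvature}, \eqref{eqn:algebra} and~\ref{P:H}, its curvature is the cross product with
\[
-\tfrac{\kappa}{2}\,\theta\times\theta+DA+\tfrac12A\times A=\tfrac12\left(s^2+r^2+2Hr-\kappa\right)\theta\times\theta .
\]
Hence $\nabla$ is flat along the circle
\begin{equation}\label{eqn:circle}
s^2+r^2+2Hr=\kappa .
\end{equation}
We parameterise this circle by $s+i(r+H)=\zeta\sqrt{\kappa+H^2}$, where $\zeta=e^{i\phi}$. Then $\nabla$ is a Laurent polynomial in $\zeta$, and is the adjoint form of the family in~\cite{Hit90,Bob91}. The values of $\zeta\in\C^\times$ with $r=0$ are the \emph{Sym points}. There $\nabla$ is pulled back from a flat connection on $TY\otimes\C$. For a minimal surface in $\Sp^3$ they are $\zeta=\pm1$.

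Differentiating with respect to $\phi$ gives
\begin{equation}\label{eqn:A prime}
A'=-(r+H)\,\theta+s\,\st\theta .
\end{equation}
By~\eqref{eqn:algebra} we have $\nabla N=DN+s\,\st\theta-r\,\theta$, and so
\begin{equation}\label{eqn:gauge}
\nabla N=B+A' .
\end{equation}
Thus, for every $\zeta$, the forms $A'$ and $-B$ differ by a $\nabla$-exact form.

\emph{Notation.} A dash denotes the derivative with respect to $\phi$. A dot denotes the derivative with respect to a deformation parameter $t$ at $t=0$. All integrals are over $M$.

\section{Deformations of Constant Mean Curvature Surfaces}\label{sec:deform}
A \emph{deformation} is a path $(\st_t,H_t,f_t)$ of triples satisfying~\ref{P:conf}--\ref{P:full}. We require that $\st_t$ is smooth in all variables, and that $H_t$ and $f_t$ are smooth paths in $\R$ and $C^3(M,Y)$. Nothing is assumed about the behaviour of the branch points. Let $W=\dot f$, and let $t\mu+O(t^2)$ be the Beltrami coefficient of $\st_t$ relative to $\st_0$. Define
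\[
a=\int d\sigma,\qquad v=\int\ip{W,N}\,d\sigma,\qquad \Pi=\int q\mu\;dx\,dy .
\]
These are the area, the variation of enclosed volume, and the pairing of the Hopf differential with the variation of conformal type.

We identify the bundles $f_t^*TY$ by parallel transport in $t$. Then $\dot\theta=DW$, and~\eqref{eqn:curvature} gives $\dot DZ=\kappa(\theta\times W)\times Z$. Holding $\zeta$ fixed, we find $\dot\nabla Z=\alpha\times Z$, where
\begin{equation}\label{eqn:alpha}
\alpha=\kappa\,\theta\times W+s\,DW+r\,(\st\theta)^{\displaystyle\cdot}+\dot s\,\theta+\dot r\,\st\theta,
\qquad (\st\theta)^{\displaystyle\cdot}=\st DW+\dot\st\,\theta .
\end{equation}
The connections are flat for all $t$, so $\alpha$ is $\nabla$-closed. By Stokes' theorem,
\begin{equation}\label{eqn:stokes}
\int\ip{\alpha\wedge\nabla Z}=0\quad\text{for every smooth section $Z$ of $E$.}
\end{equation}

\begin{defn}
The \emph{Wronskian} of the deformation is
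\[
Q(\zeta)=\int\ip{\alpha\wedge A'} .
\]
\end{defn}

On a torus the connections are generically diagonal. There $Q$ is, up to a constant, the Wronskian in $t$ and $\phi$ of the logarithms of the two holonomies, which is the quantity studied in~\cite{CO18}. The closing conditions have the same effect in any genus. If we follow a Sym point, so that $r\equiv0$ and $s^2\equiv\kappa$, then $\alpha=s\nabla W$ is exact and $Q$ vanishes. The next lemma makes this precise.

\begin{lem}\label{lem:first}
For any deformation, $\dot a=-2Hv$ and
\[
Q=2r\left((\kappa+H^2)\,v-a\dot H\right).
\]
\begin{proof}
We pair each term of~\eqref{eqn:alpha} with $\theta$ and $\st\theta$.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|c|c|c|}
\hline
$\beta$ & $\theta\times W$ & $DW$ & $\st DW$ & $\dot\st\,\theta$ & $\theta$ & $\st\theta$\\ \hline\hline
$\int\ip{\beta\wedge\theta}$ & $-2v$ & $0$ & $2Hv$ & $0$ & $0$ & $-2a$\\ \hline
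$\int\ip{\beta\wedge\st\theta}$ & $0$ & $-2Hv$ & $0$ & $0$ & $2a$ & $0$\\ \hline
\end{tabular}
\end{center}
The entries for $\theta\times W$, $\theta$ and $\st\theta$ are pointwise computations. Those for $DW$ follow by integrating by parts, using $D\theta=0$ and $D\st\theta=2HN\,d\sigma$. Those for $\st DW$ then follow from $\ip{\st\beta\wedge\st\gamma}=\ip{\beta\wedge\gamma}$ and $\st^2=-1$. Differentiating $\st^2=-1$ shows that $\dot\st$ exchanges forms of type $(1,0)$ and $(0,1)$. Hence $\dot\st\,\theta=c\,f_z\,d\bar z+\bar c\,f_{\bar z}\,dz$ for some local function $c$, and its entries vanish by~\ref{P:conf}.

Differentiating $2a=\int\ip{\theta\wedge\st\theta}$ and using the table gives $\dot a=-2Hv$. Next, by~\eqref{eqn:A prime},
\begin{align*}
Q&=-(r+H)\left(-2\kappa v+2Hrv-2a\dot r\right)+s\left(-2Hsv+2a\dot s\right)\\
&=2v\left(\kappa(r+H)-Hr(r+H)-Hs^2\right)+2a\left(s\dot s+(r+H)\dot r\right).
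\end{align*}
By~\eqref{eqn:circle} the first bracket is $(\kappa+H^2)r$. By the derivative of~\eqref{eqn:circle} the second is $-r\dot H$.
\end{proof}
\end{lem}

We now use~\eqref{eqn:gauge} to evaluate $Q$ a second time. This shows that its leading coefficients record the change of conformal type.

\begin{lem}\label{lem:second}
For any deformation, $Q=4r\RE\Pi-4s\IM\Pi$.
\begin{proof}
The section $N$ is smooth by Lemma~\ref{lem:basic}, so~\eqref{eqn:gauge} and~\eqref{eqn:stokes} give $Q=-\int\ip{\alpha\wedge B}$. We have $\ip{(\theta\times W)\wedge B}=-\ip{W,\theta\times B}$. By~\eqref{eqn:B zero}, only two terms of~\eqref{eqn:alpha} contribute:
\begin{equation}\label{eqn:two terms}
Q=-s\int\ip{DW\wedge B}-r\int\ip{(\st\theta)^{\displaystyle\cdot}\wedge B}.
\end{equation}
Both integrands are continuous, so it suffices to compute them where $\lambda\neq0$.

The metric induced by $f_t$ is a multiple of $|dz+(t\mu+O(t^2))\,d\bar z|^2$. Differentiating its $d\bar z^2$ coefficient gives $2\ip{D_{\bar z}W,f_{\bar z}}=\lambda^2\mu$. Write $B=B_z\,dz+B_{\bar z}\,d\bar z$. Then~\eqref{eqn:B} yields
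\[
\ip{D_{\bar z}W,B_z}=-q\mu,\qquad \ip{D_zW,B_{\bar z}}=-\bar q\bar\mu .
\]
Therefore
\[
\ip{DW\wedge B}=(q\mu-\bar q\bar\mu)\,dz\wedge d\bar z=4\IM(q\mu)\,dx\wedge dy .
\]

Where $\lambda\neq0$, the normal is differentiable in $t$, and~\eqref{eqn:algebra} gives $(\st\theta)^{\displaystyle\cdot}=DW\times N+\theta\times\dot N$. The last term is normal to the surface, so it pairs to zero with $B$. Since $N\times f_z=if_z$, we have $N\times B=-iB_z\,dz+iB_{\bar z}\,d\bar z$. Hence
\begin{align*}
\ip{(\st\theta)^{\displaystyle\cdot}\wedge B}&=\ip{DW\wedge(N\times B)}\\
&=-i(q\mu+\bar q\bar\mu)\,dz\wedge d\bar z=-4\RE(q\mu)\,dx\wedge dy .
\end{align*}
Substituting into~\eqref{eqn:two terms} completes the proof.
\end{proof}
\end{lem}

\begin{lem}\label{lem:identity}
For any deformation, $\Pi$ is real and
\begin{equation}\label{eqn:identity}
2\Pi=(\kappa+H^2)\,v-a\dot H .
\end{equation}
\begin{proof}
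The circle~\eqref{eqn:circle} has positive radius, so $r$ and $s$ are linearly independent functions on it. Compare their coefficients in Lemmata~\ref{lem:first} and~\ref{lem:second}.
\end{proof}
\end{lem}

As a check, consider an immersion with a normal variation $W=\varphi N$. Then $\mu=-2\varphi\bar q/\lambda^2$, and~\eqref{eqn:identity} is the integral over $M$ of the Jacobi equation for $\varphi$.

\section{Analytic Sets in Hilbert Space}\label{sec:analytic}
Lemma~\ref{lem:identity} constrains paths of surfaces. To bound the set of all surfaces, we must cover it by countably many smooth families, even though it may have singular points. We use the theorem of \L{}ojasiewicz that the zero set of a real-analytic function on a finite-dimensional real-analytic manifold is a locally finite union of connected real-analytic submanifolds~\cite[\S2]{BM88}. All our manifolds are second countable.

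\begin{lem}\label{lem:rank}
Let $S$ be a finite-dimensional real-analytic manifold and let $h:S\to\R^n$ be real-analytic. Then $S$ is a countable union of connected real-analytic submanifolds on each of which $h$ has constant rank. If $\operatorname{rank}dh\leq k$ everywhere, then $h(S)$ is a countable union of real-analytic submanifolds of dimension at most $k$.
\begin{proof}
We may assume that $S$ is connected. The set where $dh$ has less than its maximal rank is a proper analytic subset, and so is a countable union of submanifolds of smaller dimension. The first claim follows by induction on $\dim S$. The second follows from the constant rank theorem.
\end{proof}
\end{lem}

\begin{lem}\label{lem:fredholm}
Let $\mathcal O$ be an open subset of a separable real Hilbert space, and let $F$ and $G$ be real-analytic maps from $\mathcal O$ to Hilbert spaces. Suppose that $dF$ is Fredholm at each point of $\mathcal Z=\{F=0,\ G=0\}$. Then $\mathcal Z$ is a countable union of finite-dimensional real-analytic submanifolds of $\mathcal O$.
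\begin{proof}
Let $p\in\mathcal Z$, and let $P$ be the orthogonal projection onto the range of $dF_p$. Then $PF$ is a submersion at $p$ with finite-dimensional kernel. By the analytic implicit function theorem, the zeroes of $PF$ near $p$ form a finite-dimensional real-analytic submanifold. Within it, $\mathcal Z$ is the zero set of the real-analytic function $\|F\|^2+\|G\|^2$. So the claim holds in a neighbourhood of $p$. By separability, countably many such neighbourhoods cover $\mathcal Z$.
\end{proof}
\end{lem}

Call a finite-dimensional real-analytic manifold $S$ a \emph{family} if it parameterises triples satisfying~\ref{P:conf}--\ref{P:full}, in such a way that the conformal type $\tau:S\to\T$ and the mean curvature $H:S\to\R$ are real-analytic and every smooth path in $S$ is a deformation. We also require that $f$ depends smoothly on the point of $S$, as an element of $C^3(M,Y)$.

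\begin{lem}\label{lem:families}
For each $\kappa$ and $g$ there are countably many families such that every triple satisfying~\ref{P:conf}--\ref{P:full} belongs to one of them, up to a diffeomorphism of $M$ isotopic to the identity and an isometry of $Y$.
\begin{proof}
Given a complex structure, choose smooth Beltrami differentials $\mu_1,\dots,\mu_d$ representing a real basis of the tangent space to $\T$. For $\tau$ in a small ball $U\subset\R^d$, the complex structures $\st_\tau$ with Beltrami coefficient $\sum\tau_j\mu_j$ give a real-analytic chart of $\T$~\cite{IT92}. Countably many of these charts cover $\T$, and we work in one of them.

Give $Y^\circ=\{y\in\R^3:1+\kappa|y|^2>0\}$ the metric $4(1+\kappa|y|^2)^{-2}|dy|^2$. This is $Y$ if $\kappa\leq0$, and is $\Sp^3$ minus a point if $\kappa=1$. A smooth map from $M$ to $\Sp^3$ omits a point, so after a rotation we may assume $f(M)\subset Y^\circ$.

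Let $\mathcal H^k$ denote the $L^2$ Sobolev spaces on $M$. Recall that $\mathcal H^5\subset C^3$ and that $\mathcal H^3$ is a Banach algebra. Let
\[
\mathcal O\subset U\times\R\times\mathcal H^5(M,\R^3)
\]
be the open set of $(\tau,H,f)$ such that $f(M)\subset Y^\circ$ and $f$ has an immersed point that is not umbilic. By Lemma~\ref{lem:basic}, this last condition is equivalent to~\ref{P:full} for solutions of~\ref{P:conf} and~\ref{P:H}. Define
\[
F=D\st_\tau\theta-H\,\theta\times\theta,\qquad
G=\ip{\theta,\theta}-\ip{\st_\tau\theta,\st_\tau\theta},
\]
where $G$ is a symmetric two-tensor. Then $F=0$ is~\ref{P:H} and $G=0$ is~\ref{P:conf}.

Both maps take values in $\mathcal H^3$. They are polynomial in $H$, $f$, $(1+\kappa|f|^2)^{-1}$ and the derivatives of $f$ up to order two, with smooth coefficients depending analytically on $\tau$. Hence they are real-analytic. The derivative of $F$ with respect to $f$ is a Laplacian plus terms of lower order, so it is Fredholm. The finitely many remaining variables do not affect this. Zeroes of $F$ are smooth by elliptic regularity. Now apply Lemma~\ref{lem:fredholm}.
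\end{proof}
\end{lem}

\section{The Tangent Space to $\Cg(\kappa)$}\label{sec:tangent}
On a family $S$, the area $a$ is a function and $v$ and $\Pi$ are one-forms. The form $v$ is obtained by pulling back the volume form of $Y$ to $S\times M$ and integrating over $M$, so it is closed. Lemmata~\ref{lem:first} and~\ref{lem:identity} become
\begin{equation}\label{eqn:forms}
da=-2Hv,\qquad 2\Pi=(\kappa+H^2)\,v-a\,dH .
\end{equation}
Taking exterior derivatives gives
\begin{equation}\label{eqn:closed}
dH\wedge v=0,\qquad d\Pi=0 .
\end{equation}

Holomorphic quadratic differentials form the complex cotangent space of $\T$, under the pairing with Beltrami differentials~\cite{IT92}. By Lemma~\ref{lem:basic}, each point $p\in S$ therefore determines a \emph{nonzero} complex linear functional
\[
\ell_p:T_{\tau(p)}\T\to\C,\qquad [\mu]\mapsto\int q\mu\;dx\,dy,
\]
and $\Pi_p=\ell_p\circ d\tau_p$.

\begin{thm}\label{thm:main}
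For every $g\geq1$ and $\kappa\in\{1,0,-1\}$, the set $\Cg(\kappa)$ is a countable union of real-analytic submanifolds of $\T$ of dimension at most $d-1$. These can be chosen so that each one of dimension $d-1$ is foliated by complex hypersurfaces.
\begin{proof}
By Lemma~\ref{lem:families}, $\Cg(\kappa)$ is a countable union of sets $\tau(S)$, where $S$ is a family. By Lemma~\ref{lem:rank} we may assume that $\tau$ has constant rank on $S$. Since $\Pi$ is real, the image of $d\tau_p$ lies in the kernel of $\IM\ell_p$. As $\ell_p$ is complex linear and nonzero, this kernel is a real hyperplane. So the rank is at most $d-1$, and the first claim follows from the constant rank theorem.

Suppose that the rank is $d-1$. Locally, choose a submanifold $S'\subset S$ that $\tau$ maps diffeomorphically onto the local image of $S$, which is a hypersurface. Its tangent space at $\tau(p)$ is all of $\ker\IM\ell_p$. Hence $\Pi$ is nowhere zero on $S'$, and its kernel corresponds to the complex hyperplane $\ker\ell_p$. By~\eqref{eqn:closed} this distribution is integrable. Its leaves have complex tangent spaces, and so are complex hypersurfaces.
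\end{proof}
\end{thm}

\section{Prescribed Mean Curvature}\label{sec:fixed}
So far we have used only the imaginary part of $\Pi$ to bound the rank. When $H$ is fixed, equation~\eqref{eqn:closed} usually makes the real part vanish as well, so that the whole Wronskian is zero.

\begin{thm}\label{thm:fixed H}
For every $g\geq1$ and $\kappa\in\{1,0,-1\}$, the set $\Cg(\kappa,H)$ has codimension at least two for all but countably many $H\in\R$. For surfaces in $\R^3$, the whole set $\Cg(0)$ has codimension at least two.
\begin{proof}
Apply Lemma~\ref{lem:rank} to the function $H$ on the families of Lemma~\ref{lem:families}. We obtain countably many connected families, on each of which either $H$ is constant or $dH$ is nowhere zero. Let $\mathcal E$ be the countable set of values of $H$ on families of the first kind.

Let $H_0\notin\mathcal E$. Then $\Cg(\kappa,H_0)$ is the union of the images of the manifolds $S_0=S\cap\{H=H_0\}$, where $S$ is of the second kind. On such an $S$, equation~\eqref{eqn:closed} shows that $v$ is pointwise a multiple of $dH$. So both $v$ and $dH$ vanish on $S_0$, and by~\eqref{eqn:forms} so does $\Pi$. The image of $d\tau_p$ on $T_pS_0$ therefore lies in $\ker\ell_p$, which has real dimension $d-2$. Lemma~\ref{lem:rank} gives the first claim.

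If $\kappa=0$ then $H\neq0$ by Lemma~\ref{lem:basic}. Replacing $f$ by $cf$, for real $c\neq0$, replaces $H$ by $H/c$ and keeps the conformal type. Hence $\Cg(0)=\Cg(0,H_0)$ for every $H_0\neq0$, and we may choose $H_0\notin\mathcal E$.
\end{proof}
\end{thm}

In genus one, the statement for $\R^3$ says that only countably many conformal types occur. This agrees with the observation in~\cite{CS16} that the spectral curves of such tori form a totally disconnected set.

\section{Consequences}\label{sec:consequences}
We first answer Bryant's question. We then treat embedded and non-orientable surfaces, and end with the limits of the method.

\begin{cor}\label{cor:bryant}
For every $g\geq1$ there is a meagre subset of the moduli space of genus $g$, of measure zero and of Hausdorff dimension at most $d-1$, such that every Riemann surface $X$ outside it has the following properties.
\begin{enumerate}[label=(\roman*)]
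\item $X$ has no conformal immersion of constant mean curvature into $\Sp^3$, $\R^3$ or $\mathbb H^3$. In particular, it has no conformal minimal immersion into $\Sp^3$.
\item Every nonconstant weakly conformal harmonic map $X\to\Sp^3$ is a branched cover of a great two-sphere.
\item The least $n$ for which $X$ has a conformal minimal immersion into $\Sp^n$ is four.
\end{enumerate}
\begin{proof}
Take the image of $\Cg(1)\cup\Cg(0)\cup\Cg(-1)$ in the moduli space, which is locally a finite quotient of $\T$. Theorem~\ref{thm:main} gives the bounds on its size. For $X$ outside it, every solution of~\ref{P:conf} and~\ref{P:H} fails~\ref{P:full}. This gives (i). It also gives (ii), since a nonconstant weakly conformal harmonic map into $\Sp^3$ can lie in a round sphere only if that sphere is great. Part (iii) follows from (i) and Bryant's theorem~\cite{Bry82} that $n=4$ suffices.
\end{proof}
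\end{cor}

Choi and Schoen~\cite{CS85} proved that the embedded minimal surfaces of genus $g$ in $\Sp^3$ form a compact set in the smooth topology. Their conformal types therefore form a compact meagre set, which is nowhere dense by Baire's theorem.

Lawson~\cite{Law70} also immersed every closed non-orientable surface other than the projective plane minimally in $\Sp^3$. The corresponding question about conformal types has the same answer.

\begin{cor}
Let $M'$ be a closed non-orientable surface with $\chi(M')\leq0$. The conformal types of minimal immersions $M'\to\Sp^3$ lie in a countable union of real-analytic submanifolds of positive codimension in the Teichm\"uller space of $M'$.
\begin{proof}
Let $M$ be the orientation cover, with deck transformation $\iota$. The Teichm\"uller space $\T'$ of $M'$ is a submanifold of $\T$ of dimension $d/2$. It has charts given by real combinations of Beltrami differentials with $\iota^*\mu=\bar\mu$, and its tangent spaces span those of $\T$ over $\C$. Repeat the proof of Lemma~\ref{lem:families} with these charts, adding the equations $H=0$ and $f\circ\iota=f$ to $G$. This covers the minimal immersions of $M'$ by countably many families.

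For such an immersion $N\circ\iota=-N$, so $\iota^*(q\,dz^2)=-\bar q\,d\bar z^2$. It follows that $\ell_p$ takes purely imaginary values on $T_{\tau(p)}\T'$. It is not zero there, because this space spans $T_{\tau(p)}\T$ over $\C$. Since $\Pi$ is real, the image of $d\tau_p$ lies in the kernel of $\ell_p$, a proper subspace of $T_{\tau(p)}\T'$. Apply Lemma~\ref{lem:rank}.
\end{proof}
\end{cor}

Theorem~\ref{thm:main} is sharp in two respects. The products of two circles in $\Sp^3$ realise every rectangular torus, so $\mathcal C_1(1)$ does contain hypersurfaces. Also, $\Cg(1,0)$ is dense in $\T$ for every $g$. Indeed, period coordinates show that any Riemann surface with a nonzero abelian differential can be approximated by ones whose periods lie in $\mathbb Q+i\mathbb Q$. These are branched covers of the square torus, and hence of the Clifford torus.

We do not expect the codimension to be sharp for unbranched minimal immersions of genus $g\geq2$. A parameter count suggests that only countably many conformal types occur, but we have not proved this. The Wronskian supplies one complex covector, whereas the dimension of $\T$ grows with $g$. Nor does our argument exhibit a specific Riemann surface that has no conformal minimal immersion into $\Sp^3$.

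\begin{thebibliography}{HHT26}

\bibitem[BM88]{BM88}
Bierstone E and Milman P~D.
\newblock Semianalytic and subanalytic sets.
\newblock \emph{Publications Math\'ematiques de l'IH\'ES}, 67:5--42, 1988.

\bibitem[Bob91]{Bob91}
Bobenko A~I.
\newblock All constant mean curvature tori in $\R^3$, $S^3$, $H^3$ in terms of theta-functions.
\newblock \emph{Mathematische Annalen}, 290:209--245, 1991.

\bibitem[BPP08]{BPP08}
Bohle C, Peters G~P, and Pinkall U.
\newblock Constrained Willmore surfaces.
\newblock \emph{Calculus of Variations and Partial Differential Equations}, 32:263--277, 2008.

\bibitem[Bry82]{Bry82}
Bryant R~L.
\newblock Conformal and minimal immersions of compact surfaces into the 4-sphere.
\newblock \emph{Journal of Differential Geometry}, 17:455--473, 1982.

\bibitem[Car07]{Car07}
Carberry E.
\newblock Minimal tori in $S^3$.
\newblock \emph{Pacific Journal of Mathematics}, 233(1), 2007.

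\bibitem[CO18]{CO18}
Carberry E and Ogilvie R.
\newblock Whitham deformations and the space of harmonic tori in $\Sp^3$, 2018.
\newblock arXiv:1802.04950.

\bibitem[CS16]{CS16}
Carberry E and Schmidt M~U.
\newblock The prevalence of tori amongst constant mean curvature planes in $\R^3$.
\newblock \emph{Journal of Geometry and Physics}, 106:352--366, 2016.

\bibitem[CS85]{CS85}
Choi H~I and Schoen R.
\newblock The space of minimal embeddings of a surface into a three-dimensional manifold of positive Ricci curvature.
\newblock \emph{Inventiones Mathematicae}, 81:387--394, 1985.

\bibitem[Gol84]{Gol84}
Goldman W~M.
\newblock The symplectic nature of fundamental groups of surfaces.
\newblock \emph{Advances in Mathematics}, 54:200--225, 1984.

\bibitem[HHS18]{HHS18}
Heller L, Heller S, and Schmitt N.
\newblock Navigating the space of symmetric CMC surfaces.
\newblock \emph{Journal of Differential Geometry}, 110:413--455, 2018.

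\bibitem[HHT26]{HHT26}
Heller L, Heller S, and Traizet M.
\newblock The enclosed volume for periodic constant mean curvature surfaces, 2026.
\newblock arXiv:2601.14935.

\bibitem[Hit90]{Hit90}
Hitchin N~J.
\newblock Harmonic maps from a 2-torus to the 3-sphere.
\newblock \emph{Journal of Differential Geometry}, 31:627--710, 1990.

\bibitem[Hit02]{Hit02}
Hitchin N~J.
\newblock The Wess--Zumino term for a harmonic map.
\newblock \emph{Journal f\"ur die reine und angewandte Mathematik}, 543:83--101, 2002.

\bibitem[IT92]{IT92}
Imayoshi Y and Taniguchi M.
\newblock \emph{An Introduction to Teichm\"uller Spaces}.
\newblock Springer, Tokyo, 1992.

\bibitem[KM58]{KM58}
Koszul J-L and Malgrange B.
\newblock Sur certaines structures fibr\'ees complexes.
\newblock \emph{Archiv der Mathematik}, 9:102--109, 1958.

\bibitem[KS13]{KS13}
Kuwert E and Sch\"atzle R.
\newblock Minimizers of the Willmore functional under fixed conformal class.
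\newblock \emph{Journal of Differential Geometry}, 93:471--530, 2013.

\bibitem[Law70]{Law70}
Lawson H~B.
\newblock Complete minimal surfaces in $S^3$.
\newblock \emph{Annals of Mathematics}, 92:335--374, 1970.

\bibitem[Sim83]{Sim83}
Simon L.
\newblock Asymptotics for a class of non-linear evolution equations, with applications to geometric problems.
\newblock \emph{Annals of Mathematics}, 118:525--571, 1983.

\end{thebibliography}
\end{document}
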